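# The holes of planar Brownian motion form a connected graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost surely any two points off a planar Brownian path can be joined by an arc that meets the path in finitely many points. In particular, the adjacency graph of its complementary components is connected. This answers a long-standing question of Burdzy and Werner. We prove more: every point of the trace has arbitrarily small neighbourhoods with finite boundary. The proof combines the rewiring property of the critical Brownian loop soup with the geometry of level lines of the Gaussian free field.

## 1. Introduction

The *holes* of a closed planar set are the components of its complement. Two holes are *adjacent* if their boundaries meet.

Kavvadias and Miller [KM] describe a self-touching $\mathrm{SLE}_\kappa(\rho)$ curve on Liouville quantum gravity through a gluing of its holes. A basic question about any such curve is whether the adjacency graph of the holes is connected. For $\mathrm{SLE}_\kappa$ with $\kappa\in(4,8)$, connectivity implies conformal removability, and hence uniqueness of the gluing [KMS]. The following results are known.

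- For $\mathrm{SLE}_\kappa$ the graph is connected when $4<\kappa\le\kappa_0\approx5.62$ (Gwynne–Pfeffer [GP]).
- For $\kappa<8$ close to $8$ it is disconnected, and the curve contains a Sierpiński carpet (Liu–Zhuang [LZ]).
- It is connected for the SLE fan (Doherty–Kavvadias–Miller [DKM]).
- Both behaviours occur for two-valued sets of the Gaussian free field (Aru–Sepúlveda [AS]).

The prototype of these problems is the same question for planar Brownian motion; see [MP, Open Problem 4] and [Bu2, Problem 2]. It is recorded as open in [GP, DKM, LZ]. The trace is known to have cut points [Bu1, La], but this does not rule out pieces of the trace that no finite set can cut. We show that there are no such pieces.

A point of a metric space $X$ is *regular* if it has arbitrarily small closed neighbourhoods whose boundary in $X$ is finite. The space is *rim-finite* if all its points are regular.

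**Theorem 1.** *Let $X=B[0,1]$ be the trace of a planar Brownian motion or, more generally, the union of finitely many independent such traces. Almost surely $X$ is rim-finite.*

**Corollary 2.** *Almost surely the following hold.*

1. *Every point of the plane is surrounded by arbitrarily small Jordan curves that meet $X$ in a finite set.*
2. *Any two points of $\mathbb C\setminus X$ are joined by an arc that meets $X$ in a finite set. The adjacency graph of the holes is connected.*
3. *The set of points of $X$ that lie on the boundary of no hole is totally disconnected.*
4. *For each $\delta>0$, every family of disjoint connected subsets of $X$ of diameter at least $\delta$ is finite. In particular, $X$ contains no topological Sierpiński carpet.*
5. *The topological Hausdorff dimension of $X$ is $1$.*

Item 5 solves the planar case of a problem of Balka, Buczolich and Elekes [BBE]. We do not address conformal removability of the trace.

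**Idea of the proof.** Brownian excursions together with an independent critical loop soup can be coupled with a Gaussian free field (GFF) $\varphi$ [ALS2]. Reconnecting the paths at intersection points does not change their occupation field. This rewiring principle goes back to Werner [We]; see also [LQW].

In Section 4 we show that, in any annulus, rewiring produces a finite cut with positive probability. In Section 5 we deduce that, given $\varphi$, a set of small dimension along which the field has bounded height contains no irregular point of the excursions. In Section 6 we show that every continuum in the excursions meets such a set. For this we lower the height of the field in small steps. At each step the continuum either follows us down or passes through the boundary contact set of an $\mathrm{SLE}_4(\rho)$ with $\rho$ close to $0$.

Throughout, a *continuum* is a compact connected set with more than one point. Events defined by the existence of finite cuts are analytic, hence universally measurable.

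## 2. Reduction to excursions

Brownian motion is normalised to have generator $\Delta$, and $\lambda=\sqrt{\pi/8}$. Let $\Xi$ be a Poisson process of Brownian excursions in the unit disc $\mathbb D$, with intensity $\lambda^2/2$ times the excursion measure. Let $E\subset\mathbb D$ be the union of their traces. Only finitely many excursions meet a given compact subset of $\mathbb D$. Sections 3–6 prove the following.

**Theorem 3.** *Almost surely every point of $E$ is regular.*

We also use a classical fact from curve theory.

**Lemma 2.1.** *A compact metric space with an irregular point contains a continuum of irregular points.*

*Proof.* Let $x$ be irregular. Let $\mathcal N$ be the family of closed neighbourhoods of $x$ with finite boundary, and let $Q=\bigcap\mathcal N$. The family is stable under finite intersections, so every open set containing $Q$ contains a member of $\mathcal N$. Hence $Q\ne\{x\}$.

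If $Q$ were disconnected, there would be an open set $O\ni x$ with $\partial O\cap Q=\emptyset$ and $Q\not\subset\overline O$. Choose $N\in\mathcal N$ disjoint from $\partial O$. Then $N\cap\overline O\in\mathcal N$, a contradiction.

Finally, suppose $y\in Q\setminus\{x\}$ were regular. The complement of a small open neighbourhood of $y$ with finite boundary would then belong to $\mathcal N$, again a contradiction. ∎

*Proof of Theorem 1 from Theorem 3.* Regularity passes to subspaces. With positive probability exactly $k$ excursions hit the circle of radius $1/2$. After hitting it they are independent Brownian motions stopped on $\partial\mathbb D$.

By scaling and absolute continuity, $\bigcup_{i\le k}B^i[\delta,1]$ is therefore a.s. rim-finite, for every $\delta>0$ and all starting points. So the irregular points of $X$ lie in the finite set $\bigcap_\delta\bigcup_iB^i[0,\delta]$. By Lemma 2.1 there are none. ∎

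*Proof of Corollary 2.* We use the plane separation theorem [Wh, VI.3.1]. It says that if $A$ is compact, $A'$ is closed, $A\cap A'$ is totally disconnected, $a\in A\setminus A'$ and $a'\in A'\setminus A$, then any neighbourhood of $A$ contains a Jordan curve that separates $a$ from $a'$ and meets $A\cup A'$ only in $A\cap A'$.

For item 1, take for $A$ a small closed neighbourhood of $a$ in $X$ with finite boundary. Take $a'$ far away and $A'=\overline{X\setminus A}\cup\{a'\}$.

For item 2, let $x,y\notin X$. Cover the segment $[x,y]$ by finitely many Jordan domains from item 1, of diameter less than $\operatorname{dist}(\{x,y\},X)$, none containing another. Two such domains that overlap have intersecting boundaries. Following these boundaries gives a path, hence an arc, from $x$ to $y$ that meets $X$ in a finite set. Successive holes along the arc are equal or adjacent.

The points of $X$ on a curve from item 1 lie on boundaries of holes. This gives item 3.

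For item 4, cover $X$ by finitely many relatively open sets of diameter less than $\delta$ with finite boundaries. Every connected subset of diameter at least $\delta$ meets one of these boundaries. A carpet contains uncountably many disjoint arcs, so $X$ contains no carpet.

The topological Hausdorff dimension is the infimum of those $d$ for which there is a basis whose boundaries have Hausdorff dimension at most $d-1$, where $\dim\emptyset=-1$. Item 5 follows. ∎

## 3. Known results that we use

For a domain $D$, let $\mu^D_{x,y}$ be the measure on Brownian paths in $D$ from $x$ to $y$, of total mass $G_D(x,y)$. The loop measure is $\int dx\,\mu^D_{x,x}(d\gamma)/t_\gamma$, where $t_\gamma$ is the duration. The *loop soup* in $D$ is the Poisson process whose intensity is half the loop measure. Unless stated otherwise, we forget roots and orientations.

Let $\mathcal L$ be a loop soup in $\mathbb D$, independent of $\Xi$. Let $\Lambda$ be the centred occupation field of $\mathcal L$ plus the occupation measure of $\Xi$. Let $\mathbb A$ be the closure of the set of points joined to $\partial\mathbb D$ within a finite union of paths of $\mathcal L\cup\Xi$.

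**(F1) Isomorphism** [ALS2, Propositions 5.3 and 5.5]. One can couple $(\mathcal L,\Xi)$ with a GFF $\varphi$ in $\mathbb D$ with boundary value $\lambda$ so that $\Lambda=\frac12{:}\varphi^2{:}$ and $\mathbb A$ is the first passage set of $\varphi$ of level $0$. Here, with $\varphi=\Phi+\lambda$, we write ${:}\varphi^2{:}={:}\Phi^2{:}+2\lambda\Phi+\lambda^2$.

Both identities concern only the joint law of $(\varphi,\Lambda,\mathbb A)$. By resampling $\varphi$, we may and do assume that

$$\varphi\text{ and }(\mathcal L,\Xi)\text{ are conditionally independent given }(\Lambda,\mathbb A).\tag{3.1}$$

**(F2) Two-valued sets** [ASW; AS, Section 3; ALS1]. Consider a GFF with constant boundary value $w$ in a Jordan domain $O$, and let $a\le w\le b$ with $b-a\ge2\lambda$. There is a unique thin local set $A\subset O$, connected to the boundary, with boundary values in $\{a,b\}$. It is a conformally covariant function of the field, and it a.s. misses any given point.

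The components of $O\setminus A$ are Jordan domains, which we call *cells*. Each cell has a *value*, $a$ or $b$. Given the cells and their values, the field is a sum of independent GFFs in the cells with these boundary values.

For $M\ge2\lambda$, let $A_M$ be the two-valued set of $\varphi$ with values $0$ and $M$. The first passage set is the closure of $\bigcup_MA_M$.

Suppose that we explore two-valued sets inside cells for finitely many rounds, with all values in $[0,M]$. If we complete this by a two-valued set with values $0$ and $M$ in every final cell, uniqueness shows that we obtain $A_M$. Consequently,

$$\text{the explored set lies in }A_M,\text{ and cells of value }0\text{ are disjoint from }\mathbb A.\tag{3.2}$$

**(F3) The case $b-a=2\lambda$** [AS, Section 3.2.1; ALS2, Section 5.1, for local finiteness]. For $0<\varepsilon<2\lambda$, we call the two-valued set with values $w-\varepsilon$ and $w-\varepsilon+2\lambda$ the *$\varepsilon$-splitting* of $O$. Its cells are the *low* and *high children* of $O$.

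Only finitely many children meet any compact subset of $O$. The splitting is a countable union of disjoint crosscuts of $O$. Each crosscut borders one low child and one high child, and meets the closure of no other child. In particular, the closures of the high children are disjoint within $O$.

The splitting is constructed from countably many level lines. Each is an $\mathrm{SLE}_4(\rho_1;\rho_2)$ in a component of the complement of the earlier ones. When the low side of a line faces an arc of $\partial O$, the weight on that side is $-\varepsilon/\lambda$. Apart from countably many endpoints, high children touch $\partial O$ only where one of these lines hits $\partial O$ on its low side.

**(F4) Boundary hitting** [MW, Theorem 1.8]. For $\rho\in(-2,0)$, an $\mathrm{SLE}_4(\rho)$ in the half-plane with force point $0^+$ hits $B(1,\delta)$ with probability $\delta^{(\rho+2)^2/4+o(1)}$.

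**(F5) Cut points** [Bu1, La]. Almost surely there is $t\in(0,1)$ with $B[0,t]\cap B[t,1]=\{B_t\}$.

## 4. Rewiring in an annulus

Let $U=\{1<|z|<6\}$ and $V=\{2\le|z|\le5\}$. A *state* $\omega$ consists of countably many loops in $U$ and finitely many *bridges*. Bridges are paths in $U$ with endpoints on $\partial V$, all endpoints being distinct. Let $Y(\omega)$ be the set of endpoints.

Two states are *equivalent* if they have the same $Y$ and one is obtained from the other by replacing finitely many paths with finitely many paths of the same total occupation measure. Such a replacement preserves the union of the traces. Let $\mathcal I$ be the $\sigma$-field of measurable sets that are invariant under equivalence.

Let $\bar\mu$ be the probability measure proportional to $\iint_{\partial V\times\partial V}\mu^U_{y,y'}\,dy\,dy'$. Let $\nu_N$ be the law of $N$ independent bridges with law $\bar\mu$, together with an independent loop soup in $U$. Put $\nu=\sum_{N\ge0}\nu_N$.

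A state is *good* if the union of its bridges is covered by finitely many compact sets of diameter less than $1$, any two of which have finite intersection. Write $\mathcal G$ for this event. Fix an invariant function $q$ that equals $\nu_N(\mathcal G\mid\mathcal I)$ on states with $N$ bridges.

**Proposition 4.1.** *We have $q>0$, $\nu$-almost everywhere.*

We use the intersection local time $\alpha(ds\,dt)$ of two Brownian paths $W,W'$. It is the $L^2$ limit of $p_\delta(W_s-W'_t)\,ds\,dt$ as $\delta\to0$, where $p_\delta$ is the heat kernel [LG1, LG2]. The following support property is classical; we include a proof.

**Lemma 4.2.** *Let $W,W'$ be independent planar Brownian motions. Almost surely, for all open intervals $I,J$ with $W(I)\cap W'(J)\ne\emptyset$, this intersection is infinite and $\alpha(I\times J)>0$.*

*Proof.* For $s'\ge0$ put $I_k=[s'+4^{-k-1},s'+4^{-k}]$ and

$$\xi_k=2^k\operatorname{diam}W(I_k)+16^k\iint_{I_k^2}\log_+\frac{2^{-k}}{|W_u-W_{u'}|}\,du\,du'.$$

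These variables are i.i.d. and have an exponential moment. So there is a constant $K$ such that a.s., for all large $n$, we have $\sum_{n<k\le2n}\xi_k\le Kn$ for every $s'\in4^{-2n}\mathbb Z\cap[0,n]$.

Given any $s$, take the grid point $s'\in[s,s+4^{-2n})$ and put $d_k=2^k\sup_{u\in I_k}|W_u-W_s|$. Lévy's modulus of continuity gives

$$d_k\le\sum_{k\le j\le2n}2^{k-j}\xi_j+C\sqrt n\,2^{k-2n}.$$

Summing over $k$ shows that, for large $n$, some $k\in(n,2n]$ has $d_k+\xi_k\le4K$.

Condition on $W$ and start a Brownian motion at $W_s$. For such a $k$, put $r=2^{-k}$. The intersection local time of $I_k\times[r^2,2r^2]$ has first moment at least $cr^2$ and second moment at most $Cr^4$. It is therefore positive with probability bounded below. By Blumenthal's law, it is a.s. positive for infinitely many of these intervals. The resulting intersection points tend to $W_s$ and differ from it.

Now apply this at the first time in $J_0$ at which $W'$ lies in $W(I_0)$, for all compact intervals $I_0,J_0$ with rational endpoints. ∎

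Suppose that two distinct times of a state, on the same path or on different paths, have the same position. Cutting at both times produces four ends, which can be paired in three ways. We call the resulting states the *switches* at this pair of times. They are equivalent to the original state.

**Lemma 4.3.** *Let $Z$ be a $\nu$-null set. There is a conull set $\Omega_0$, disjoint from $Z$, such that every $\omega\in\Omega_0$ has the following properties.*

- *Each point of $Y(\omega)$ is visited only once.*
- *If two disjoint open time intervals $I,J$ have intersecting images, then the images have infinitely many common points. Moreover, at some pair of times in $I\times J$ with the same position, all switches belong to $\Omega_0$.*

*Proof.* Let $\alpha_\omega$ be the intersection local time on pairs of distinct times of $\omega$. By the Markov property, cutting at a time marked according to Lebesgue measure gives

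$$\mu^U_{a,b}(d\gamma)\,ds\mapsto\int_Udz\,\mu^U_{a,z}\otimes\mu^U_{z,b},\qquad \mu^{\rm loop}(d\gamma)\,ds\mapsto\int_Udz\,\mu^U_{z,z}.$$

Apply these identities twice, insert $p_\delta(z-z')$, and let $\delta\to0$. This gives the standard Palm formula for intersection local time [LG1]. After cutting at a pair marked by $\alpha$, the common point $z$ is integrated against Lebesgue measure, and every piece independently carries the measure $\mu^U$ between its endpoints. By Mecke's formula, the uncut loops form an independent soup.

The measures $\mu^U$ are reversible, so the same formula can be read backwards for each pairing of the four ends. Each pairing therefore yields a measure on states that is absolutely continuous with respect to $\nu$. Thus, for any null set $Z'$,

$$\alpha_\omega\{\text{pairs with a switch in }Z'\}=0\quad\text{for }\nu\text{-a.e. }\omega.\tag{4.1}$$

Let $Z_0$ consist of $Z$, the states with an endpoint visited twice, and the states for which the conclusion of Lemma 4.2 fails for two disjoint intervals. This set is null, by local absolute continuity with respect to independent Brownian motions. Let $Z_{j+1}$ be the union of $Z_j$ and the exceptional set in (4.1) for $Z'=Z_j$. Take $\Omega_0$ to be the complement of $\bigcup_jZ_j$. ∎

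The next lemma says that the bridges can be rewired to follow prescribed routes.

**Lemma 4.4.** *Let $\omega\in\Omega_0$. Let $K$ be the union of its bridges and finitely many of its loops. Let $S\subset K$ be compact, and suppose that the two endpoints of each bridge lie in one component of $S$. Then for every open set $O\supset S$ there is an equivalent state in $\Omega_0$ whose bridges lie in $K\cap O$.*

*Proof.* Divide the paths forming $K$ into finitely many closed time intervals, called pieces, whose images have diameter less than $\frac12\operatorname{dist}(S,O^c)$.

Consider each pair of pieces that are not neighbours in time and whose images meet. Choose two times with the same position, one in or next to each piece. Lemma 4.3 gives infinitely many possible positions, so we can make all chosen times distinct and avoid the division times. Surround the chosen times by disjoint open intervals that contain no division time.

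Cut the paths at the division times and the chosen times, and identify the two times in each chosen pair. This gives a finite graph $\Gamma$. The points of $Y$ have degree $1$, the other division times have degree $2$, and the chosen pairs have degree $4$. The graph does not change when a chosen pair is moved within its two intervals.

Let $\Gamma'$ be the subgraph formed by the pieces that meet $S$ and their neighbours in time. All these pieces lie in $O$. Any two points in a component of $S$ are linked by a chain of pieces that meet $S$, with consecutive pieces intersecting. Hence the endpoints of each bridge are joined by a path in $\Gamma'$.

The sum modulo $2$ of these paths has odd degree exactly on $Y$. It therefore contains edge-disjoint trails that pair up $Y$. The remaining edges of $\Gamma$ have even degree at every vertex, so they decompose into closed trails.

This decomposition prescribes a pairing at each vertex of degree $4$. Carry out these switches one at a time, using Lemma 4.3 in the reserved intervals to stay in $\Omega_0$. The final bridges are the chosen trails in $\Gamma'$. ∎

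We now use small loops to find routes that pass through local cut points.

**Lemma 4.5.** *For $\nu$-a.e. $\omega$ one can choose $K,S,O$ as in Lemma 4.4 so that $K\cap O$ is covered by finitely many compact sets of diameter less than $1$ with pairwise finite intersections.*

*Proof.* **Step 1: loops with a local cut point.** Give the loops independent uniform roots and orientations. By (F5) and absolute continuity, the first half of almost every loop $\ell$ splits into two subpaths $\beta_1,\beta_2$ that meet in a single point $p(\ell)$. Choose the cut time as a measurable function of the increments of this half.

Almost surely the second half of $\ell$ avoids $p(\ell)$. By translation invariance, the loop measure gives no mass to loops with $p(\ell)$ in a given set of zero area.

Every piece of a Brownian path disconnects some disc from infinity. The loop measure is invariant under similarities. Hence, for some $R$, the set

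$$\mathcal M=\{\ell\subset B(0,R):\ \beta_1\text{ disconnects }0\text{ from }\infty,\ \beta_2\text{ disconnects }1\text{ from }\infty\}$$

has positive loop measure. Its elements have diameter between $1$ and $2R$.

**Step 2: a forest with detours.** Condition on the bridges, and let $K_0$ be their union. It has zero area, and its components are arcwise connected. Choose a finite embedded forest $S_0\subset K_0$ that joins the endpoints of each bridge. Make the points of $Y$ vertices, and subdivide until all edges have diameter less than $1/10$.

For each edge $e$ choose an interior point $a_e$. Choose disjoint discs $B_e\subset U$ centred at these points, of diameter less than $1/10$, such that $B_e$ meets $S_0$ only in the interior of $e$.

Take points $b_j\in e\setminus\{a_e\}$ tending rapidly to $a_e$. The sets of loops $a_e+(b_j-a_e)\mathcal M$ are disjoint and have the same positive measure. So the soup a.s. has a loop $\ell_e\subset B_e$ in one of them. Its cut point $p_e$ is not in $K_0$.

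The edge $e$ contains $a_e$ and $b_j$ and leaves $B_e$, so it meets both $\beta_1$ and $\beta_2$. In each $\beta_i$ take an arc from $p_e$, stopped when it first meets $e$. The two arcs share only $p_e$. Replace the part of $e$ between their endpoints by their union.

Doing this for every edge gives an embedded forest $S$ in $K=K_0\cup\bigcup_e\ell_e$. Near $p_e$, the set $K$ coincides with $\beta_1\cup\beta_2$.

**Step 3: the cover.** Cutting $S$ at the points $p_e$ gives compact stars $S_v$ of diameter less than $1/2$, one for each vertex $v$. If $v$ is an end of $e$, let $\beta_{e,v}$ be the subpath of $\ell_e$ on the side of $v$.

Choose $r\in(0,1/10)$ so small that the discs $\overline B(p_e,r)$ are disjoint, avoid $K_0$ and the other chosen loops, and meet $\ell_e$ only in $\beta_1\cup\beta_2$. Put $B_*=\bigcup_eB(p_e,r)$ and

$$C_v=\{z:\operatorname{dist}(z,S_v\setminus B_*)\le\delta\}\ \cup\ \bigcup_{e\ni v}\big(\beta_{e,v}\cap\overline B(p_e,r)\big).$$

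For $v\neq v'$, the compact set $S_v\setminus B_*$ is disjoint from $S_{v'}\setminus B_*$ and from every $\beta_{e,v'}\cap\overline B(p_e,r)$. So for small $\delta$ the sets $C_v$ have diameter less than $1$ and meet one another only at the points $p_e$.

Let $O$ be the union of $B_*$ and the open $\delta$-neighbourhood of $S\setminus B_*$. Then $K\cap O\subset\bigcup_vC_v$. ∎

*Proof of Proposition 4.1.* The set $Q=\{q=0\}$ is invariant, and $\nu(Q\cap\mathcal G)=0$. Apply Lemma 4.3 with $Z=Q\cap\mathcal G$. By Lemmas 4.4 and 4.5, almost every state is equivalent to a good state in $\Omega_0$. That state is not in $Q$, so neither is the original one. ∎

## 5. Small subsets of $A_M$ contain no irregular point

**Proposition 5.1.** *For every $M\ge2\lambda$ there is $s(M)>0$ such that the following holds for almost every $\varphi$. If $T\subset A_M$ has Hausdorff dimension less than $s(M)$, then, conditionally on $\varphi$, almost surely every point of $T\cap E$ is regular in $E$.*

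Put $r_k=8^{-k}$. Fix $n$ and $z$ with $\overline B(z,r_n)\subset\mathbb D$. For $n<k\le2n$, let $U_k=z+r_kU$ and $V_k=z+r_kV$. The annuli $U_k$ have disjoint closures.

A *crossing* is a subpath that joins $\partial U_k$ and $\partial V_k$ through $U_k\setminus V_k$. Cut the paths of $\mathcal L\cup\Xi$ at the ends of all crossings. This produces finitely many pieces, of three kinds:

- crossings;
- bridges in some $U_k$, with endpoints on $\partial V_k$;
- *exterior pieces*, which avoid every $V_k$.

Let $\omega_k$ be the state formed by the bridges in $U_k$ and the loops contained in $U_k$, rescaled to $U$. Let $N_k$ be its number of bridges.

The next lemma is a form of Werner's spatial Markov property [We].

**Lemma 5.2.**

(a) *Condition on the crossings, the exterior pieces, and the uncut paths that are not contained in any $U_k$. Then the $\omega_k$ are independent, and $\omega_k$ has the law of $\nu$ conditioned on its endpoint set.*

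(b) *Condition instead on the ends of the crossings on the sets $\partial U_k$, and on how they are paired through the bridges. Then all bridges and the soups in the $U_k$ are independent. The density of each rescaled bridge with respect to $\bar\mu$ lies in $[C^{-1},C]$ on paths whose ends lie on prescribed circles of $\partial V$, and vanishes elsewhere. The constant $C$ is universal.*

*Proof.* By first-entrance and last-exit decompositions, the weight of a path is the product of the weights of its pieces. An oriented loop with $m$ exterior pieces has an extra factor $1/m$, for the choice of the first piece.

Let $\mathbf e$ and $\mathbf e^\partial$ be the measures on oriented exterior pieces with both ends on $\bigcup_k\partial U_k$, and with the initial end on $\partial\mathbb D$, respectively. Let $\chi_{x,y}$ be the measure on crossings from $x$ to $y$. The joint law of all the pieces is proportional to

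$$\sum_{m,l}\frac1{m!\,l!}\prod_{i\le m}\tfrac12\mathbf e(d\gamma_i)\prod_{j\le l}\lambda\mathbf e^\partial(d\gamma'_j)\ \sum_\pi\prod_{\{x,x'\}\in\pi}\iint\chi_{x,y}\otimes\mu^{U_k}_{y,y'}\otimes\chi_{y',x'}\,dy\,dy'.$$

Here $\pi$ runs over the pairings of the free ends in which each pair lies on a single $\partial U_k$.

To verify this, use the exponential formula. There are $2^{m-1}(m-1)!$ ways to join $m$ labelled pieces into a cycle. This gives the factor $1/(2m)$, which is that of the soup. There are $2^mm!$ ways to join them into a chain between two boundary pieces. This gives the factor $\lambda^2/2$, which is that of $\Xi$.

Both claims follow from this product form. For (b), note that the mass of $\chi_{x,y}$ is the boundary Poisson kernel between the two circles of a component of $U_k\setminus V_k$. After rescaling, it is bounded above and below. ∎

For $c\in(0,1)$, let $H(z,n)$ be the event that $q(\omega_k)\ge c$ for at least $n/2$ indices $k$. Let $F(z,n)$ be the event that $H(z,n)$ holds and no $\omega_k$ is good.

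**Lemma 5.3.** *Almost surely $\mathbb P(F(z,n)\mid\varphi)\le(1-c)^{n/2}$.*

*Proof.* Replacing one $\omega_k$ by an equivalent state changes finitely many paths of $\mathcal L\cup\Xi$. It preserves their total occupation measure and the union of their traces. So it changes neither $\Lambda$ nor $\mathbb A$ nor $H(z,n)$.

Let $\Psi$ be a bounded function of the configuration that is invariant in $\omega_k$. By Lemma 5.2, the law of $\omega_k$ has a density with respect to $\nu$ that depends only on $Y(\omega_k)$. Also, the other data are conditionally independent of $\omega_k$ given $Y(\omega_k)$. Integrating out those data leaves an invariant function of $\omega_k$. Hence

$$\mathbb E[\Psi\,\mathbf 1_{\mathcal G^c}(\omega_k)]=\mathbb E[\Psi\,(1-q(\omega_k))].$$

Apply this for each $k$ in turn. For bounded $g\ge0$ we obtain

$$\mathbb E[g(\Lambda,\mathbb A)\mathbf 1_{F}]=\mathbb E\Big[g(\Lambda,\mathbb A)\mathbf 1_H\prod_k(1-q(\omega_k))\Big]\le(1-c)^{n/2}\,\mathbb E[g(\Lambda,\mathbb A)].$$

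The claim now follows from (3.1). ∎

**Lemma 5.4.** *For every $M$ one can choose $c>0$ so that, for all $z$ and $n$ as above,*

$$\mathbb P\big(\operatorname{dist}(z,A_M)\le r_{2n},\ H(z,n)^c\big)\le5\cdot8^{-5n}.$$

*Proof.* Put $\eta=2^{-160}$. If $n$ conditionally independent events each have conditional probability at most $\eta$, then

$$\mathbb P(\text{at least }n/10\text{ of them occur})\le2^n\eta^{n/10}=8^{-5n}.\tag{5.1}$$

Each of the five steps below discards at most $n/10$ indices $k$, outside an event of probability at most $8^{-5n}$. All constants depend only on $M$.

Fix smooth probability densities $f$ and $\sigma$, with $f$ supported in $\{3\le|x|\le4\}$, and $\sigma$ radial and supported in the unit disc. Put $f_k(x)=r_k^{-2}f((x-z)/r_k)$ and $\sigma_k(x)=r_k^{-2}\sigma(x/r_k)$.

**Step 1: averages of the field.** Condition on $A_M$ and its values, and assume $\operatorname{dist}(z,A_M)\le r_{2n}$. Then $\varphi$ is the sum of a function with values in $[0,M]$ and a zero-boundary GFF $\Phi'$ in $\mathbb D\setminus A_M$.

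The cells are simply connected, and $\operatorname{dist}(\cdot,A_M)\le7r_k$ on $U_k$. Hardy's inequality for simply connected domains [An] states that $\int u^2/\operatorname{dist}(\cdot,\partial O)^2\le16\int|\nabla u|^2$ for $u\in H^1_0(O)$. It gives

$$\sum_kr_k^{-2}\int_{U_k}u^2\le C\int|\nabla u|^2\qquad\text{for }u\in H^1_0(\mathbb D\setminus A_M).$$

On the support of $f_k$ we have $(u*\sigma_k)^2\le Cr_k^{-2}\int_{U_k}u^2$. Hence the Gaussian vector $(\Phi'*\sigma_k)_k$ in $\bigoplus_kL^2(f_k\,dx)$ has a covariance operator of norm at most $C$ and trace at most $Cn$.

By Gaussian concentration, $\sum_k\langle(\varphi*\sigma_k)^2,f_k\rangle\le K_0n$ with conditional probability at least $1-8^{-5n}$. Discard the indices whose term exceeds $10K_0$.

**Step 2: harmonic parts.** Drop the conditioning, and write $\varphi=h_k+\Phi_k$ in $U_k$. Here $h_k$ is harmonic, and the $\Phi_k$ are independent zero-boundary GFFs, independent of $(h_k)_k$.

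The variables $\langle(\Phi_k*\sigma_k)^2,f_k\rangle$ are i.i.d. By (5.1) we may discard those that exceed a large constant. On the support of $f_k$ we have $h_k=(\varphi-\Phi_k)*\sigma_k$. So the remaining indices satisfy $\langle h_k^2,f_k\rangle\le K_1$.

**Step 3: occupation.** Let $g_k(x)=(G_{\mathbb D}-G_{U_k})(x,x)$ and $\Theta_k=\langle\Lambda+\frac12g_k,f_k\rangle$. By (F1),

$$\Theta_k=\tfrac12\big\langle{:}\Phi_k^2{:}+2h_k\Phi_k+h_k^2,\ f_k\big\rangle.$$

Given $(h_k)_k$, these variables are independent. Their conditional second moments are bounded when $\langle h_k^2,f_k\rangle\le K_1$. By (5.1) we may retain only indices with $\Theta_k\le K_2$.

**Step 4: the number of bridges.** The loops not contained in $U_k$ have mean occupation density $\frac12g_k$ in $U_k$. Therefore

$$\Theta_k=\Theta_k^0+\sum_{b\text{ bridge of }\omega_k}\int f(b_t)\,dt.$$

Here $\Theta_k^0$ is the centred occupation field of the soup in $U_k$, tested against $f_k$. Its law does not depend on $k$.

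Under the conditioning of Lemma 5.2(b), all these terms are independent. Each bridge term is nonnegative, and it exceeds a fixed positive constant with probability bounded below. So there is $N_*$ such that $\Theta_k\le K_2$ has conditional probability at most $\eta$ whenever $N_k>N_*$. By (5.1) we may retain only indices with $N_k\le N_*$.

**Step 5: the value of $q$.** Keep the same conditioning. If $N_k\le N_*$, then $q(\omega_k)<c$ has conditional probability at most

$$\max_{N\le N_*}C^N\nu_N(q<c).$$

By Proposition 4.1 this is at most $\eta$ for small $c$. A last use of (5.1) leaves at least $n/2$ indices with $q(\omega_k)\ge c$. ∎

*Proof of Proposition 5.1.* We first check that a good state gives a finite cut. Suppose that $\omega_k$ is good, and let $(C_j)$ be its cover, scaled back to $U_k$. In the interior of $V_k$, the set $E$ lies in the union of the bridges.

Let $X_1$ be the union of $\overline B(z,3r_k)$ and the sets $C_j$ that meet this disc. Let $X_2$ be the union of $\mathbb C\setminus B(z,4r_k)$ and the other sets $C_j$. These closed sets cover $E$ and have finite intersection. So $E\cap X_1\subset B(z,4r_k)$ has finite boundary in $E$, and it is a neighbourhood of every point of $E\cap B(z,3r_k)$.

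Take $c$ from Lemma 5.4, and define $s=s(M)$ by $8^{-2s}=(1-c)^{1/2}$. Lemma 5.3 then reads $\mathbb P(F(z,n)\mid\varphi)\le r_{2n}^s$.

Let $\mathcal Z_n$ be the set of $z\in\frac14r_{2n}\mathbb Z^2$ with $\overline B(z,r_n)\subset\mathbb D$. It has $O(8^{4n})$ points. By Lemma 5.4 and Borel–Cantelli, a.s. for all large $n$, the event $H(z,n)$ holds for every $z\in\mathcal Z_n$ within distance $r_{2n}$ of $A_M$.

Now condition on $\varphi$. By countable additivity we may assume that $T$ is relatively compact in $\mathbb D$. For each $m$, cover $T$ by discs $B(z_j,r_{2n_j})$ that meet $T$, with

$$n_j\ge m,\qquad z_j\in\mathcal Z_{n_j},\qquad\sum_jr_{2n_j}^s\le2^{-m}.$$

By Borel–Cantelli, a.s. for all large $m$, none of the events $F(z_j,n_j)$ occurs. For large $m$ all the events $H(z_j,n_j)$ occur. Every disc of the cover is then surrounded by a good annulus of size at most $r_m$. Hence every point of $T\cap E$ is regular. ∎

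## 6. Every continuum meets a small set

For a cell $O$, let $T(O,\varepsilon)$ be the set of points of $\partial O$ that lie on the boundary of a high child in the $\varepsilon$-splitting of $O$.

**Lemma 6.1.** *If $\varepsilon\le\lambda/4$, then a.s. $\dim_HT(O,\varepsilon)\le4\varepsilon/\lambda$.*

*Proof.* Put $d=\varepsilon/\lambda$, and first take $O=\mathbb D$. By (F4), scaling and Borel–Cantelli, the intersection of an $\mathrm{SLE}_4(-d)$ with a compact subset of $(0,\infty)$ has upper box dimension at most $1-(2-d)^2/4<d$.

By Girsanov's theorem, a force point on the other side does not affect this local property. Indeed, that force point is at positive distance from the driving function at the relevant hitting times. The uniformising maps in (F3) extend analytically across the open arcs of $\partial\mathbb D$. So $T_0=T(\mathbb D,\varepsilon)$ is covered by countably many compact sets of upper box dimension less than $d$.

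For a general cell, condition on $O$ and let $\psi:\overline{\mathbb D}\to\overline O$ be a Riemann map. The law of $T_0$ is rotation invariant. So $T(O,\varepsilon)$ has the law of $\psi(e^{i\theta}T_0)$, with $\theta$ uniform and independent of $T_0$. It therefore suffices to show that $\dim_H\psi(e^{i\theta}S)\le4d$ a.s., for each fixed $S\subset\partial\mathbb D$ of upper box dimension less than $d$.

For a dyadic arc $J$ of level $n$ with midpoint $\zeta_J$, put $z_J=(1-2^{-n})\zeta_J$. Since $O$ has finite area,

$$\sum_{J\text{ of level }n}\big(2^{-n}|\psi'(z_J)|\big)^2\le C.$$

So at most $C2^{n/2}$ arcs of level $n$ have $2^{-n}|\psi'(z_J)|>2^{-n/4}$. The probability that $e^{i\theta}S$ meets one of them is at most $C2^{n(d-1/2)}$, which is summable.

Koebe's distortion theorem now shows the following, a.s. for all large $n$. If $J$ has level $n$ and $\zeta\in J\cap e^{i\theta}S$, then

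$$|\psi(\zeta)-\psi(z_J)|\le C\sum_{m\ge n}2^{-m/4}\le C'2^{-n/4}.$$

Hence $\psi(e^{i\theta}S)$ is covered by $O(2^{nd})$ discs of radius $O(2^{-n/4})$. ∎

Start with $\mathbb D$, which has value $\lambda$, and repeatedly apply the $\lambda$-splitting to every cell of positive value. We call $\mathbb D$ and the resulting cells *principal*.

**Lemma 6.2.** *Almost surely, no two distinct points lie together in infinitely many principal cells.*

*Proof.* We begin with an estimate for the $\lambda$-splitting of the strip $\mathbb R\times(0,\pi)$:

$$\mathbb P\big(\text{some child meets both }\{\operatorname{Re}\le0\}\text{ and }\{\operatorname{Re}\ge L\}\big)\le Ce^{-cL}.\tag{6.1}$$

By (F1), (3.2) and conformal invariance, the low children avoid a Poisson process of excursions. Disjoint rectangles of width $1$ independently contain an excursion from bottom to top, each with the same positive probability. This proves (6.1) for low children. The case of high children follows by changing the sign of the field.

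Suppose that $a',b'$ lie in a cell at hyperbolic distance $L$. We use strip coordinates in that cell, with $a'$ at $i\pi/2$ and $b'$ at $L+i\pi/2$. Call the pair *spanned* if a child meets both $\{\operatorname{Re}\le L/3\}$ and $\{\operatorname{Re}\ge2L/3\}$.

Let $\mathcal B(g,j_0)$ be the event that, for some $j\ge j_0$, a principal cell of generation $g$ contains a spanned pair in $2^{-j-3}\mathbb Z^2$ with $L\ge2^{j/2}$. By (6.1) and Fatou's lemma,

$$\mathbb P\Big(\liminf_{g\to\infty}\mathcal B(g,j_0)\Big)\le\sum_{j\ge j_0}C\,16^je^{-c2^{j/2}}\longrightarrow0\qquad(j_0\to\infty).\tag{6.2}$$

Suppose now that nested principal cells $O_g$ contain two points $a\ne b$ for all $g$. The successive values at a fixed point form a simple random walk stopped at $0$. So $\bigcap_gO_g$ contains no rational point, and the inradius of $O_g$ tends to $0$.

Take any $j_0$ so large that $\sum_{j\ge j_0}2^{-j/4}<|a-b|$. For large $g$, the inradius of $O_g$ is less than $2^{-j_0}$. Consider the hyperbolic geodesic of $O_g$ from $a$ to $b$. For some $j\ge j_0$, it has Euclidean length at least $2^{-j/4}$ in the region

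$$\{2^{-j-1}\le\operatorname{dist}(\cdot,\partial O_g)<2^{-j}\}.$$

So it has two points in this region at hyperbolic distance at least $c2^{3j/4}$. They lie within bounded hyperbolic distance of grid points $a',b'\in2^{-j-3}\mathbb Z^2$.

In the strip, $\operatorname{Re}$ is monotone along geodesics and $1$-Lipschitz for the hyperbolic metric. In the coordinates given by $a',b'$, we thus have $\operatorname{Re}a\le C$ and $\operatorname{Re}b\ge L-C$. Since $O_{g+1}$ contains $a$ and $b$, the pair $a',b'$ is spanned.

Hence $\liminf_g\mathcal B(g,j_0)$ occurs for all large $j_0$. By (6.2), this has probability zero. ∎

We now define the set that all continua will meet. For each $M\in\{3\lambda,4\lambda,\dots\}$, choose an integer $m\ge4$ with $4/m<s(M)$, and put $\varepsilon_M=\lambda/m$.

Call a principal cell *$M$-admissible* if it and all its ancestors have value at most $M-2\lambda$. From each such cell start an *$M$-descent*. That is, apply the $\varepsilon_M$-splitting to the cell, then to each low child, and so on, stopping at value $0$. A descent takes at most $M/\varepsilon_M$ rounds, and all values stay in $[0,M]$.

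Let $T_*$ be the union of

- the sets $T(O,\varepsilon_M)\cap\mathbb D$, over all $M$ and all cells $O$ that are split in an $M$-descent, and
- a countable dense subset of each crosscut in the $\lambda$-splittings of the principal cells.

This is a countable union of sets determined by $\varphi$. By (3.2) and Lemma 6.1, each of these sets lies in some $A_M$ and has dimension less than the corresponding $s(M)$. Proposition 5.1 therefore gives

$$\text{almost surely, }T_*\text{ contains no irregular point of }E.\tag{6.3}$$

**Proposition 6.3.** *Almost surely, every continuum $C\subset\mathbb A\cap\mathbb D$ meets $T_*$.*

*Proof.* Say that $C$ *enters* a cell if it meets the cell and is not contained in it.

By Lemma 6.2 there is a last principal cell that contains $C$. Its value is positive, by (3.2). Suppose first that $C$ meets none of its children. Then $C$ is covered by countably many disjoint crosscuts. A continuum is not a countable disjoint union of two or more nonempty closed sets (Sierpiński's theorem). So $C$ is a subarc of one crosscut, and it meets $T_*$.

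Otherwise $C$ enters a principal cell. This cell is $M$-admissible for some $M$, and we follow its $M$-descent.

Suppose that $C$ enters a cell $O$ of the descent. By (3.2), $O$ has positive value. If $C$ meets a low child of $O$, then it enters that child, and we continue there. The descent has finitely many rounds, so we reach a cell $O$ of positive value that $C$ enters without meeting any low child.

Let $C'$ be a component of $C\cap O$. It is covered by the closures of the high children. By (F3), these closures are disjoint and locally finite in $O$. So $C'\subset\overline H$ for a single high child $H$.

Since $C\not\subset O$, the boundary bumping theorem shows that $\overline{C'}$ meets $\partial O$. Any point of $\overline{C'}\cap\partial O$ lies in $C\cap\partial H\cap\partial O$, and hence in $T_*$. ∎

*Proof of Theorem 3.* Suppose that $E$ has an irregular point. Apply Lemma 2.1 to a compact neighbourhood of that point in $E$. This gives a continuum of points that are irregular in the neighbourhood, hence in $E$. Since $E\subset\mathbb A$, Proposition 6.3 shows that the continuum meets $T_*$. This contradicts (6.3). ∎
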